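\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fq}{\mathfrak q}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
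\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The Poisson formula for singular measures on a connected Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected Lie group and $\mu$ an adapted probability measure on $G$ with a finite first moment. We prove that the Poisson boundary of $\mu$ is a homogeneous space of $G$, provided only that $\mu$ is not carried by countably many cosets of a proper analytic normal subgroup. The isotropy algebra is read off from the Lyapunov filtration of the adjoint representation. The measure need not be spread out, and its support may have Hausdorff dimension zero. It follows that the Choquet-Deny theorem holds for such a measure exactly when no Lyapunov exponent is negative, and that the solutions of the Choquet-Deny equation in any dual Banach space correspond isometrically to the vectors fixed by the isotropy group.
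\end{abstract}

\maketitle

\section{Introduction}

Furstenberg's Poisson formula \cite{Fu} describes the bounded solutions of
\begin{equation}\label{harm}
h(g)=\int_G h(gg')\,\mu(dg')
\end{equation}
when $\mu$ is an absolutely continuous probability measure on a connected semisimple Lie group with finite centre. They are the functions
\begin{equation}\label{poisson}
h(g)=\int_{G/H}F(gy)\,\sigma(dy),\qquad F\in L^\infty(G/H),
\end{equation}
for a suitable closed subgroup $H$ and a probability measure $\sigma$ on $G/H$. The theory was developed by Azencott \cite{Az}. Raugi \cite{Ra} extended the formula to all connected Lie groups under a first moment condition, and Jaworski \cite{Ja} to almost connected groups without it. In all of this work $\mu$ is \emph{spread out}, i.e., one of its convolution powers is nonsingular. Bounded solutions of \eqref{harm} are then right uniformly continuous, so that a group element which the random walk contracts to the identity can be ignored.

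For singular measures this argument is not available, and much less has been established. Guivarc'h \cite{Gu} proved that bounded harmonic functions on a nilpotent group are constant under a moment condition. Jaworski and Raja \cite{JR} obtained \eqref{poisson} for every measure on a compactly generated totally disconnected group of polynomial growth. Brofferio \cite{Br} related the boundary of a purely atomic measure to that of the countable group which carries it. Recently B\'enard and Frisch \cite{BF} determined the connected Lie groups on which \emph{every} adapted measure has only constant bounded harmonic functions. This leaves the problem of finding the boundary of a given singular measure on a general connected Lie group. The problem also limits the theory of Jaworski and Neufang \cite{JN}. They represent the solutions of the Choquet-Deny equation in a dual Banach space on the abstract boundary of $\mu$, but their description in terms of a homogeneous space \cite[Remark 6.7]{JN} is confined to spread out measures.

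We will show that, for adapted measures with a finite first moment, \eqref{poisson} holds on every connected Lie group as soon as $\mu$ is not carried by countably many cosets of a proper analytic normal subgroup (Theorem \ref{main}). The Lie algebra of $H$ is conjugate to the algebra of vectors $Z$ for which $\Ad(X_n^{-1})Z$ does not grow exponentially, where $X_n$ is the random walk. Thus the regularity assumption in Raugi's theorem can be replaced by a condition on atoms. Neither that condition nor the moment condition can simply be omitted. As consequences we decide when the Choquet-Deny theorem holds for such a measure, and we solve the Choquet-Deny equation in every dual Banach space.

The proof uses very little structure theory. We move every step of the walk by a tiny amount and estimate the resulting entropy in two ways. The limit point of the walk is a measurable function of the steps, and this forces the entropy to be small in all directions transverse to its stabilizer (Section 4). In the absence of atoms, however, the entropy is bounded below in every exponentially expanded direction, however tiny the moves are (Section 5). Hence the expanded directions lie in the stabilizer. A second entropy argument disposes of the directions with zero exponent (Section 6).

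Several of the ideas are borrowed. Exchanging steps goes back to Hewitt and Savage \cite{HS}. Magnifying a small displacement along the walk is the mechanism of the exponential drift of Benoist and Quint \cite{BQ}. Ledrappier \cite{Le} used Oseledets flags as boundaries of discrete matrix groups. Entropy between two scales, and the addition of the contributions of many steps at one scale, come from the study of self-similar measures \cite{Ho,KK}. Section 6 combines the entropy method of Kaimanovich and Vershik \cite{KV} with the principle of Ledrappier and Young \cite{LY} that zero exponents carry no entropy.

\section{Hypotheses and some special cases}

Let $G$ be a connected Lie group with Lie algebra $\fg$ and a right invariant Riemannian distance $d$, and put $|g|=d(g,e)$. The letter $C$ stands for constants. Left translation by $g$ is $e^{C|g|}$-Lipschitz. We always assume that $\mu$ is \emph{adapted}, i.e., that its support generates a dense subgroup, and that $\int|g|\,\mu(dg)<\infty$. The space of solutions of \eqref{harm} in $L^\infty(G)$ is denoted by $\cH_\mu$.

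We give $G^{\mathbb Z}$ the measure $\PP=\mu^{\mathbb Z}$ and the left shift $\theta$. A point $\om=(g_i)$ has a \emph{past} $\om^-=(g_i)_{i\le0}$ and a \emph{future} $\om^+=(g_i)_{i\ge1}$. Put
\[
X_n=g_1g_2\cdots g_n,\qquad A_n=g_{1-n}\cdots g_{-1}g_0 .
\]
The \emph{exponents} of $\mu$ are the Lyapunov exponents of $\Ad A_n$, counted with multiplicity. Define
\begin{align*}
\fp(\om)&=\{Z\in\fg\,;\ \limsup\tfrac1n\log\|\Ad(X_n^{-1})Z\|\le0\},\\
\fu(\om)&=\{Z\in\fg\,;\ \limsup\tfrac1n\log\|\Ad(X_n^{-1})Z\|<0\}.
\end{align*}
These subalgebras depend only on the future. Almost surely, the dimension of $\fu(\om)$ is the number of positive exponents and the codimension of $\fp(\om)$ is the number of negative ones.

\begin{definition}
The measure $\mu$ is \emph{diffuse} if it is not carried by countably many cosets of a proper analytic normal subgroup. It satisfies \emph{condition} (N) if, for every closed normal subgroup $J$ such that the image of $\mu$ in $G/J$ has a positive exponent, this image is not purely atomic.
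\end{definition}

A diffuse measure satisfies (N). So does every measure without positive exponents.

\begin{example}
Spread out measures are diffuse. On $SL_k(\R)\ltimes\R^k$, $k\ge2$, a measure is diffuse if and only if its linear part is not purely atomic. For an example on an arbitrary $G$, take a basis $Z_1,\dots,Z_m$ of $\fg$ and a nonatomic probability measure on a compact set of Hausdorff dimension zero in $\R$. The average of its images under the maps $t\mapsto\exp tZ_i$ is adapted and diffuse, and its support has dimension zero.
\end{example}

\begin{example}\label{atomic}
On the $ax+b$ group let $\mu$ give equal weight to $a_1(x)=3x$ and $a_2(x)=4x-3$. This measure is adapted and has no negative exponent. Let $T$ be the monoid generated by $a_1,a_2$. The inverses of $a_1$ and $a_2$ map $[0,1]$ onto disjoint subintervals. So for distinct words $w,w'$, either one of $(w'w^{-1})^{\pm1}$ has slope at least $3$, or $w'w^{-1}$ moves $[0,1]$ off itself. Hence $Ba_1T\cap Ba_2T=\emptyset$ for a small neighbourhood $B$ of $e$. The probability that $gX_n$ eventually lies in $Ba_1T$ is a harmonic function of $g$, equal to $1$ on $Ba_1$ and to $0$ on $Ba_2$. Thus Theorem \ref{main} fails without (N).
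\end{example}

\begin{example}
On a nilpotent group all exponents vanish, and Theorem \ref{main} says that $\cH_\mu$ consists of constants. By \cite[Theorem 1.1]{BF} this is false, in the absence of a moment condition, on every simply connected nilpotent group of step at least three.
\end{example}

\section{Random products and their flags}

\textbf{From here until Theorem \ref{main} we assume that $G$ is simply connected and that $\mu(\{e\})>0$.}

\begin{lemma}\label{rep}
There is a representation $\rho:G\to GL(V)$ with discrete kernel such that, for $R\ge2$, the set $\{g\,;\ |g|\le R,\ \|\rho(g)^{\pm1}\|\le R\}$ is covered by $R^C$ unit balls.
\end{lemma}

\begin{proof}
Write $G=G_r\rtimes G_s$ with $G_r$ solvable and $G_s$ semisimple. Let $Z_0$ be the intersection of the kernels of the finite dimensional representations of $G_s$. It is central in $G$. The group $G_r\rtimes(G_s/Z_0)$ is linear, and so has a faithful representation $\rho$ with closed image \cite[Section 16.2]{HN}. The set $\{\|x^{\pm1}\|\le R\}$ has polynomial covering number in $GL(V)$, and therefore also in the closed subgroup $\rho(G)$.

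It remains to see that $Z_0$ has at most $R^C$ elements with $|z|\le2R+1$. Let $G_s=KAN$ be an Iwasawa decomposition. The centre of $G_s$ is a finitely generated abelian group acting properly and cocompactly on $G_s/AN$. In a Riemannian metric invariant under the centre, the elements of a compact subset of $G_s$ move all points a bounded distance. So the word length of $z$ in the centre is at most $C(1+|z|)$.
\end{proof}

We fix $\rho$, omit it from the notation, and regard $\fg$ as a subalgebra of $\End V$. The Oseledets theorem \cite[Theorem 3.4.11]{Ar} gives almost surely a splitting $V=\bigoplus V_\lambda(\om)$, with $g_0V_\lambda(\om)=V_\lambda(\theta^{-1}\om)$, such that
\[
\tfrac1n\log\|A_nv\|\to\lambda,\qquad \tfrac1n\log\|X_n^{-1}v\|\to-\lambda
\]
uniformly over unit vectors $v\in V_\lambda(\om)$. Let $\Lambda(\om)$ be the operator equal to $\lambda$ on $V_\lambda(\om)$. Then
\begin{equation}\label{equiv}
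\Lambda(\theta^{-n}\om)=A_n\Lambda(\om)A_n^{-1},\qquad \Lambda(\om)=X_n\Lambda(\theta^n\om)X_n^{-1}.
\end{equation}
The \emph{lower flag} $\eta=(\bigoplus_{\lambda\le t}V_\lambda)_t$ depends only on the past, and the \emph{upper flag} $\xi=(\bigoplus_{\lambda\ge t}V_\lambda)_t$ only on the future. We write $\Lambda(\eta,\xi)$ for the operator determined by two opposite flags. We fix $\gamma>0$ such that distinct eigenvalues of $\Lambda$ differ by at least $\gamma$.

In a tensor space over $V$, the Oseledets splitting is the eigenspace decomposition for the Lie algebra action of $\Lambda(\om)$. By uniqueness of the splitting, every measurable equivariant family of subspaces is invariant under $\Lambda(\om)$. In particular $\fu(\om)$ and $\fp(\om)$ are the positive and the nonnegative parts of $\fg$ under $\ad\Lambda(\om)$. Let $\hat\fg$ be the Lie algebra of the Zariski closure of $\rho(G)$. By two theorems of Chevalley \cite[5.1 and 7.9]{Bo}, $\hat\fg$ is the stabilizer of a line in a tensor space, and $[\hat\fg,\hat\fg]\subseteq\fg$. The first of these shows that $\Lambda(\om)\in\hat\fg$.

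\begin{lemma}\label{conj}
Let $\Lambda\in\hat\fg$ be diagonalizable, and let $\fu^+$ and $\fu^-$ be the positive and negative parts of $\fg$ under $\ad\Lambda$. Then $Z\mapsto e^Z\Lambda e^{-Z}$ is a bijection of $\fu^+$ onto $\Lambda+\fu^+$, and this set contains every diagonalizable $\Lambda'\in\hat\fg$ with the same upper flag as $\Lambda$. The same holds for $\fu^-$ and lower flags.
\end{lemma}

\begin{proof}
The component of degree $\lambda$ of $e^Z\Lambda e^{-Z}-\Lambda$ is $-\lambda Z_\lambda$ plus a polynomial in the components of $Z$ of lower degree. This gives the bijection. The difference $\Lambda'-\Lambda$ lies in the positive part of $\hat\fg$, hence in $[\Lambda,\hat\fg]\subseteq\fg$.
\end{proof}

By Fubini's theorem we can choose $\om_0$ so that $\Lambda_0=\Lambda(\om_0)$ and $\Lambda(\om^-,\om_0^+)$ are defined and lie in $\hat\fg$, for almost every $\om^-$. From now on $\fu^\pm$ refer to $\Lambda_0$, and $U^\pm=\exp\fu^\pm$. Let $M$ be the centralizer of $\Lambda_0$ in $G$ and $P$ the stabilizer of its upper flag. By Lemma \ref{conj}, $P=MU^+$ and $P\cap U^-=\{e\}$. Applying the lemma twice we obtain unique $u(\om^-)\in U^+$ and $n(\om)\in U^-$ with
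\begin{equation}\label{frame}
\Lambda(\om)=f(\om)\Lambda_0f(\om)^{-1},\qquad f(\om)=u(\om^-)\,n(\om).
\end{equation}
In particular $\eta$ lies almost surely in one $G$-orbit. So does $\fq(\om^-)=\Ad u(\om^-)\,\fu^-$, the negative part of $\fg$ under $\ad\Lambda(\om)$.

\begin{lemma}\label{generic}
Let $\zeta$ be $\eta$ or $\fq$, and let $O$ be the orbit which contains it. An algebraic set which contains $\zeta$ with positive probability contains $O$.
\end{lemma}

\begin{proof}
We use a classical argument of Furstenberg. Since $\zeta(\om)=g_0^{-1}\zeta(\theta^{-1}\om)$, the law $\nu$ of $\zeta$ satisfies $\nu(W)=\int\nu(gW)\,\mu(dg)$. Let $k$ be the least dimension of an irreducible algebraic set of positive measure. Two such sets of dimension $k$ meet in a null set. So finitely many of them have maximal measure, and these are permuted by $\mu$-almost every $g$. Their union is closed and invariant under a dense subgroup, hence it contains $O$. Thus $k$ is at least the dimension of the Zariski closure of $O$, which is irreducible because $G$ is connected.
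\end{proof}

\section{Small changes of the steps}

We recall the compact model of the boundary, cf.\ \cite{Az} and \cite[Section 4]{JN}. The bounded left uniformly continuous harmonic functions form a commutative $C^*$-algebra under the product
\[
(h_1\diamond h_2)(g)=\lim_n\EE\,h_1(gX_n)h_2(gX_n).
\]
Choose a separable unital $G$-invariant $C^*$-subalgebra which is weakly* dense in $\cH_\mu$ and contains the functions $g\mapsto\EE F(g\xi)$, for $F$ continuous on the flag manifold. Its spectrum $Y$ is a compact metrizable $G$-space. By martingale convergence, $h\mapsto\lim h(X_n)$ is almost surely a point $y(\om)\in Y$. This point depends only on the future, and $y(\om)=g_1y(\theta\om)$. If $\sigma$ is its law and $\hat h$ is the Gelfand transform of $h$, then $h(g)=\int\hat h(gy)\,\sigma(dy)$. There is a continuous equivariant map from $Y$ to the flag manifold which takes $y(\om)$ to $\xi(\om)$.

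Let $S_y$ be the identity component of the stabilizer of $y$, and $\fs_y$ its Lie algebra. These are Borel functions of $y$. Almost surely $S_{y(\om)}$ preserves $\xi(\om)$, and $[\Lambda(\om),\fs_{y(\om)}]\subseteq\fs_{y(\om)}$ by equivariance. We give $G/S_y$ the quotient distance
\[
d(aS_y,a'S_y)=d(a'a^{-1},S_{ay}).
\]
Its balls are images of balls of $G$. So a set of diameter $r\le1$ is a union of $Ct^C$ sets of diameter at most $r/t$, for every $t\ge1$.

\begin{lemma}\label{boxes}
Given $\ep>0$ there is $r_0\in(0,1)$ with the following property. For every $r\in(0,r_0)$ there are disjoint Borel sets $Y_1,\dots,Y_k\subseteq Y$, of total measure greater than $1-\ep$, such that
\[
y,\ gy\in Y_i\ \text{ and }\ d(g,S_y)\le r_0\quad\Longrightarrow\quad d(g,S_y)\le r .
\]
\end{lemma}

\begin{proof}
Choose $r_0$ so that, for all $y$ in a set of measure greater than $1-\ep$, every element of the stabilizer of $y$ with $|g|\le r_0$ lies in $S_y$. For such $y$, no element of the compact set $\{g\,;\,|g|\le r_0,\ d(g,S_y)\ge r\}$ fixes $y$. So all of them move $y$ by more than some $\Delta(y)>0$ in a fixed metric on $Y$. Take $\Delta>0$ such that $\Delta(y)\ge\Delta$ on a subset which still has measure greater than $1-\ep$, and cut this subset into pieces of diameter at most $\Delta$. The implication follows on multiplying $g$ on the right by an element of $S_y$.
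\end{proof}

For each $\delta\in(0,1)$ fix a countable Borel partition of $G$ into sets of diameter at most $\delta$. Let $\kappa_\delta$ be the law of a pair $(g,g')$ in which $g$ has law $\mu$ and $g'$ is a conditionally independent copy of $g$ given its cell. This law is symmetric. We enlarge the probability space by giving each past step $g_i$, $i\le0$, a companion $g_i'$, the pairs being independent with law $\kappa_\delta$. Let $\cC$ denote the data consisting of the future and of the \emph{unordered} pairs $\{g_i,g_i'\}$. Given $\cC$, each past step is chosen from its pair by a fair coin. A \emph{fibre} is a set on which $\cC$ is constant.

\begin{proposition}\label{upper}
Given $\ep>0$ there is $\delta$ such that, for all large $T$, there is an event $E_T$ with $\PP(E_T)>1-\ep^2$ and the following property. The intersection of $E_T$ with any fibre is a union of at most $e^{\ep T}$ sets, and any two points $\om,\tilde\om$ in one of these sets satisfy
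\begin{equation}\label{close}
\dist\bigl(\Lambda(\tilde\om)-\Lambda(\om),\ \fs_{y(\om)}\bigr)\le e^{-\gamma T/2}.
\end{equation}
\end{proposition}

\begin{proof}
Put $m_t=1+\max(|g_{1-t}|,|g'_{1-t}|)$. Let $\beta>0$ be small; it is fixed below in terms of $\ep$ and $G$. Choose $L$ so that $\EE\,m_t1_{\{m_t>L\}}\le\beta\ep^2/4$ for every $\delta$. Apply Lemma \ref{boxes} with $\ep'=\beta\ep^2/(8L)$ in place of $\ep$, and with $r$ so small that left translations by elements with $|g|\le L$ take sets of diameter $r$ to sets of diameter at most $r_0/2$.

Choose compact sets of futures inside the events $\{y(\om)\in Y_i\}$, of total measure greater than $1-\ep'$. Take $\delta\le r_0/2$ so small that points of two different compact sets cannot be $\delta$-close in every coordinate. Let $\om$ and $\tilde\om$ be conditionally independent given $\cC$. Both have law $\PP$, and they are $\delta$-close in every coordinate. Hence, for each $t$, the points $y(\theta^{-t}\om)$ and $y(\theta^{-t}\tilde\om)$ lie in a common $Y_i$ with probability at least $1-2\ep'$. Write $y=y(\om)$, so that $y(\theta^{-t}\om)=A_ty$. If $i_t$ is the index which maximizes $\PP(A_ty\in Y_i\mid\cC)$, it follows that
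\[
\PP(A_ty\notin Y_{i_t})\le2\ep'.
\]

Call $t\in\{1,\dots,T\}$ \emph{bad} if $m_t>L$ or $A_ty\notin Y_{i_t}$. The sum of $m_t$ over the bad times has expectation at most $\beta\ep^2T/2$. Let $E_T$ be the event that this sum is at most $\beta T$, that $\|\Lambda(\theta^{-T}\om)\|\le T$, that $\ad\Lambda(\om)$ preserves $\fs_y$, and that
\begin{equation}\label{expand}
\|A_TDA_T^{-1}\|\ge e^{3\gamma T/4}\|D\|
\end{equation}
for all $D$ in the positive part of $\End V$ under $\ad\Lambda(\om)$. Then $\PP(E_T)>1-\ep^2$ for large $T$.

Fix a fibre and the set of bad times. We divide the corresponding part of $E_T$ successively, for $t=1,\dots,T$, so that on each piece the points $A_tS_y\in G/S_y$ form a set of diameter at most $r$. If $t$ is not bad, no division is needed. Indeed, the new diameter is at most $r_0/2+\delta\le r_0$ and all the points $A_ty$ lie in $Y_{i_t}$, so Lemma \ref{boxes} applies. If $t$ is bad, we divide according to the value of $g_{1-t}$ and then into at most $e^{Cm_t}$ smaller pieces. Here $C$ depends only on $G$. The total number of pieces is at most
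\[
e^{C\beta T}\sum_{j\le\beta T}\binom Tj ,
\]
which is at most $e^{\ep T}$ if $\beta$ is small enough.

Let $\om,\tilde\om$ lie in one piece, and let $A=A_T(\om)$ and $\tilde A=A_T(\tilde\om)$. Then $\tilde A=aAs$ with $|a|\le1$ and $s\in S_y$. Put $D=\Lambda(\tilde\om)-s^{-1}\Lambda(\om)s$. Both terms have upper flag $\xi(\om)$, so $D$ lies in the positive part of $\End V$. By \eqref{equiv},
\[
\tilde AD\tilde A^{-1}=\Lambda(\theta^{-T}\tilde\om)-a\Lambda(\theta^{-T}\om)a^{-1},
\]
which has norm at most $CT$. So $\|D\|\le e^{-\gamma T/2}$ for large $T$, by \eqref{expand} for $\tilde\om$. Finally $s^{-1}\Lambda(\om)s-\Lambda(\om)\in\fs_y$, because $S_y$ is connected and $[\fs_y,\Lambda(\om)]\subseteq\fs_y$. This proves \eqref{close}.
\end{proof}

\section{Entropy of the lower flag}

In this section we fix a future for which the statements of Section 3 hold with almost every past, and probabilities refer to the past. Let $\xi$ and $\fu$ be the upper flag and the algebra $\fu(\om)$ of this future. We write $\mathrm H$ for Shannon entropy, and $\cD_k(x)$ for the dyadic interval of length $2^{-k}$ which contains $x\in\R$.

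\begin{proposition}\label{lower}
Assume {\rm(N)}. Let $\ell$ be a linear functional on $\End V$ which does not vanish on $\fu$, and put $\Psi(\eta)=\ell(\Lambda(\eta,\xi))$. There is $c>0$ such that, for every $\delta\in(0,1)$,
\[
\liminf_{S\to\infty}\frac1S\int_0^1\mathrm H\bigl(\cD_S(\Psi+t)\bigm|\cD_0(\Psi+t),\,\cC\bigr)\,dt\ \ge\ c .
\]
\end{proposition}

\begin{proof}
No constant below depends on $\delta$. Put $b_i=g_{1-i}^{-1}$ and $b_i'=(g'_{1-i})^{-1}$, so that $\eta(\om)=b_1\cdots b_n\,\eta(\theta^{-n}\om)$.

\smallskip
\emph{A formula for the increments of $\Psi$.}
Represent a lower flag by the tensor product $v$ of the Pl\"ucker vectors of its members. Let $O$ be the orbit of $\eta$, let $\mathcal O$ be the closure of the set of unit vectors which represent points of $O$, and let $W$ be the span of $\mathcal O$. By Cramer's rule $\Psi=p(v)/q(v)$, where $p,q\in W^*$ and $q(v)\ne0$ when the flag is opposite to $\xi$. Hence, with $p\wedge q$ regarded as a functional on $\bigwedge^2W$,
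\begin{equation}\label{incr}
\Psi(xbv)-\Psi(xb'v)=\frac{(p\wedge q)(xbv\wedge xb'v)}{q(xbv)\,q(xb'v)} .
\end{equation}
The vector $v$ of $\eta(\om)$ spans the eigenspace of $\Lambda(\om)$ in $W$ with the least eigenvalue, say $-\chi$. All other eigenvalues are at least $-\chi+\gamma$. Since $\|q\circ A_n^{-1}\|\ge|q(v)|/\|A_nv\|$, almost surely
\begin{equation}\label{decay}
\|{\textstyle\bigwedge^2}A_n^{-1}\|\big/\|q\circ A_n^{-1}\|^2\le e^{-\gamma n+o(n)}.
\end{equation}

Let $J$ be the set of $k\in G$ such that $\Psi\circ w\circ k=\Psi\circ w$, as rational functions on $O$, for every $w\in G$. It is a closed normal subgroup. By Lemma \ref{conj}, $\Psi$ is not constant on the orbit of $\eta$ under $\exp\fu$. So $\fu$ is not contained in the Lie algebra of $J$, and the image of $\mu$ in $G/J$ has a positive exponent. By (N) there is a compact set $K_0$ with
\[
m_0=\mu\{g\in K_0\,;\ \mu(gJ)=0\}>0.
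\]
Let $\mathcal A$ be the set of pairs $(g^{-1},g'^{-1})$ such that $g$ and $g'$ lie within distance $1$ of $K_0$ and $gJ\ne g'J$. This set is bounded and symmetric, and it contains $(b_i,b_i')$ with probability at least $m_0$.

For $\tau=(b,b')\in\mathcal A$ and $x\in G$ put
\[
F_{x,\tau}(w,v)=(p\wedge q)(xwbv\wedge xwb'v),\qquad w\in G,\ v\in\mathcal O.
\]
These functions are nonzero, by \eqref{incr} and the definition of $J$. They lie in a finite dimensional space $\mathcal E$ of functions which are matrix coefficients in $w$ and quadratic forms in $v$, and which is invariant under left translation in $w$. We give $\mathcal E$ the norm $\|F\|=\max\{|F(w,v)|\,;\,|w|\le1,\ v\in\mathcal O\}$ and set
\[
N_\tau(x)=-\log_2\bigl(\|F_{x,\tau}\|\big/\|q\circ x\|^2\bigr).
\]
Then
\begin{equation}\label{lip}
|N_\tau(xg)-N_\tau(x)|\le C(1+|g|).
\end{equation}

\smallskip
\emph{The increment is often of size $2^{-N_\tau(x)}$.}
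Consider the space of $F\in\mathcal E$ which vanish whenever $w$ lies in the support of the law of $b_1\cdots b_R$. It decreases with $R$, because $\mu(\{e\})>0$. Its eventual value is invariant under translation by the inverse of the support of $\mu$, hence under $G$, and so it is zero. By compactness there are $R$ and $c_0>0$ such that, for every $F\in\mathcal E$, the element $w=b_1\cdots b_R$ satisfies
\begin{equation}\label{goodw}
|w|\le1/c_0\quad\text{and}\quad\max_{v\in\mathcal O}|F(w,v)|\ge c_0\|F\|
\end{equation}
with probability at least $c_0$.

By Lemma \ref{generic} and compactness, the value of a linear or quadratic form at the unit vector of $\eta$ is, with probability at least $0.9$, greater than a fixed multiple of its maximum on $\mathcal O$. Apply this to the three forms in \eqref{incr}. We obtain an integer $K_1$ such that, whenever $\tau\in\mathcal A$ and $w$ satisfies \eqref{goodw} for $F=F_{x,\tau}$,
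\begin{equation}\label{size}
\PP\Bigl(\bigl|\log_2|\Psi(xwb\eta)-\Psi(xwb'\eta)|+N_\tau(x)\bigr|\le K_1\Bigr)\ge\tfrac12 .
\end{equation}

\smallskip
\emph{Half of the scales are visited.}
Divide the pairs $(b_i,b_i')$ into consecutive blocks of length $R+1$, numbered from $0$. Let $x_n$ be the product of the $b_i$ which precede block $n$. Let $w_n$ be the product of the first $R$ of the $b_i$ in the block, and $\tau_n$ its last pair. By \eqref{lip}, the increments of $n\mapsto N_\tau(x_n)$ are bounded in absolute value by independent, identically distributed, integrable variables $L_n$ which do not depend on $\tau$. By \eqref{decay}, $N_\tau(x_n)\ge\gamma n/2$ for large $n$.

Choose an integer $K\ge1$ with $\EE\,L_n1_{\{L_n>K\}}\le\gamma/4$. Say that $\tau$ \emph{visits} the integer $s$ if $|N_\tau(x_n)-s|\le K$ for some $n$. An integer in $[N_\tau(e),S]$ which is not visited is skipped by one of the first $2S/\gamma+1$ increments, and that increment has $L_n>K$. By the law of large numbers, almost surely every $\tau\in\mathcal A$ visits a set of positive integers of lower density at least $1/2$.

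\smallskip
\emph{An exchange at each scale.}
Call block $n$ \emph{$s$-active} if $\tau_n\in\mathcal A$, $|N_{\tau_n}(x_n)-s|\le K$, and $w_n$ satisfies \eqref{goodw} for $F_{x_n,\tau_n}$. Let $\Sigma_s$ be the sum over $n$ of the conditional probability that block $n$ is $s$-active, given the earlier blocks. Then $\Sigma_s$ is at least $c_0$ times the measure of the set of $\tau\in\mathcal A$ which visit $s$. By Fatou's lemma the lower Ces\`aro limit of $\EE\min(\Sigma_s,1)$ is at least $c_0m_0/2$.

Let $a_s$ be the probability that some block is $s$-active. Summing the conditional probabilities up to the first active block gives
\[
a_s\ge\EE\bigl[\Sigma_s;\ \text{no block is $s$-active}\bigr]\ge\EE\min(\Sigma_s,1)-a_s .
\]
So the lower Ces\`aro limit of $a_s$ is at least $c_0m_0/4$.

Let $\iota_s$ exchange the two members of the last pair in the first $s$-active block, if there is one. Activity is symmetric in these two members, and so is $\kappa_\delta$. Hence $\iota_s$ is a measure preserving involution, and it preserves $\cC$. The steps beyond the first active block are independent of those up to it. So \eqref{size} shows that, with probability at least $a_s/2$,
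\[
2^{-s-K-K_1}\le|\Psi-\Psi\circ\iota_s|\le2^{-s+K+K_1}.
\]
Put $K_2=K+K_1+1$ and let $s\ge K_2$. On this event, for at least half of the $t\in[0,1]$, the numbers $\Psi+t$ and $\Psi\circ\iota_s+t$ lie in the same dyadic interval of length $2^{-s+K_2}$ but in different ones of length $2^{-s-K_2}$. Conditioning further on the orbit of $\iota_s$ can only decrease entropy. Therefore
\[
\int_0^1\mathrm H\bigl(\cD_{s+K_2}(\Psi+t)\bigm|\cD_{s-K_2}(\Psi+t),\,\cC\bigr)\,dt\ge\tfrac14a_s\log2 .
\]
Sum over $K_2\le s\le S-K_2$. By the chain rule, the sum of the left sides is at most $2K_2$ times the integral in the statement.
\end{proof}

\begin{corollary}\label{unstable}
If $\mu$ satisfies {\rm(N)}, then $\fu(\om)\subseteq\fs_{y(\om)}$ almost surely.
\end{corollary}

\begin{proof}
Apply Proposition \ref{upper} with $\ep=2^{-k}$. By the inequality of Markov and the lemma of Fatou, the futures for which $\PP(E_T\mid\om^+)\ge1-\ep$ for infinitely many $T$ have measure at least $1-\ep$. By the Borel-Cantelli lemma, almost every future has this property for all large $k$.

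Fix such a future, and suppose that $\fu\not\subseteq\fs_y$. Choose $\ell$ which vanishes on $\fs_y$ but not on $\fu$, and let $S$ be the integer part of $\gamma T/(2\log2)$. By \eqref{close}, on $E_T$ and given $\cC$, the variable $\cD_S(\Psi+t)$ takes at most $Ce^{\ep T}$ values. Given $\cD_0(\Psi+t)$ it always takes at most $2^S$ values. So, for infinitely many $T$,
\[
\mathrm H\bigl(\cD_S(\Psi+t)\bigm|\cD_0(\Psi+t),\cC\bigr)\le\ep T+\ep S\log2+C .
\]
The constant $c$ of Proposition \ref{lower} does not depend on $\delta$, so this is a contradiction for small $\ep$.
\end{proof}

\section{The Poisson formula}

With $f$ as in \eqref{frame}, put
\[
z(\om)=f(\om)^{-1}y(\om),\qquad c_N(\om)=f(\om)^{-1}X_Nf(\theta^N\om).
\]
Then $c_N\in M$ by \eqref{equiv}, and $z(\om)=c_N(\om)z(\theta^N\om)$. The coset $U^-c_N$ contains $u(\om^-)^{-1}X_N\,u((\theta^N\om)^-)$, and $M\cap U^-=\{e\}$. Hence $c_N$ is a function of $\om^-$ and $g_1,\dots,g_N$. The Oseledets theorem shows that
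\begin{equation}\label{neutral}
\tfrac1N\log\bigl\|(c_Ne^{-N\Lambda_0})^{\pm1}\bigr\|\to0\quad\text{in probability.}
\end{equation}
On the Lie algebra of $M$, the map $\Ad c_N$ is conjugation by $c_Ne^{-N\Lambda_0}$.

\begin{proposition}\label{past}
If $\mu$ satisfies {\rm(N)}, then $z(\om)$ is almost surely a function of the past.
\end{proposition}

\begin{proof}
Write $g_j=g_j^{\beta_j}$ for $j\ge1$, where the $g_j^0,g_j^1$ are independent with law $\mu$ and the $\beta_j$ are independent fair bits. Let $\mathrm I$ denote mutual information, and put
\[
i=\mathrm I\bigl(\beta_1;\ (z(\om),\om^-,g_1^0,g_1^1)\bigr).
\]
We show that $i=0$. Fix $\ep>0$. Let $v$ be an independent random element, uniform for right Haar measure in the ball of radius $e^{-\ep N}$ about $e$ in $M$. Put
\[
I_N=\mathrm I\bigl(\beta_1,\dots,\beta_N;\ vz(\om)\bigm|\om^-,(g_j^0,g_j^1)_{j\le N}\bigr).
\]

For a lower bound, expand $I_N$ by the chain rule. In the $j$-th term, $\beta_j$ is independent of the conditioning variables, and these determine $c_{j-1}$. So that term is at least
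\[
\mathrm I\bigl(\beta_j;\ ((c_{j-1}^{-1}vc_{j-1})\,z(\theta^{j-1}\om),\ (\theta^{j-1}\om)^-,\ g_j^0,g_j^1)\bigr).
\]
By \eqref{neutral}, $c_{j-1}^{-1}vc_{j-1}\to e$ in probability as $N\to\infty$, uniformly in $j\le N$. Mutual information is lower semicontinuous under convergence in law. Hence $\liminf I_N/N\ge i$.

For an upper bound, let $\tilde\om$ consist of an independent past and the future of $\theta^N\om$. The two sequences have the same upper flag, so $f(\theta^N\om)^{-1}f(\tilde\om)=c'u'$ with $c'\in M$ and $u'\in U^+$. The law of $c'$ does not depend on $N$. By Corollary \ref{unstable}, $u'$ fixes $z(\tilde\om)$. Therefore
\[
z(\om)=w\,z(\tilde\om),\qquad w=c_Nc'.
\]
With probability tending to $1$, $w$ lies in the set
\[
\mathcal W=\{w\in M\,;\ |w|\le e^{\ep N},\ \|(we^{-N\Lambda_0})^{\pm1}\|\le e^{\ep N}\}.
\]
By Lemma \ref{rep}, applied to $\mathcal W\mathcal W^{-1}$, this set can be divided into $e^{C\ep N}$ cells of diameter at most $e^{-\ep N}$ in $M$. Let $D$ be the cell of $w$ if $w\in\mathcal W$, and let $D=(\beta_1,\dots,\beta_N)$ otherwise. Then $\mathrm H(D)\le C\ep N+o(N)$.

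Since $\tilde\om$ is independent of $\beta_1,\dots,\beta_N$ and of the conditioning variables, adding it to the latter can only increase $I_N$. After this, $vz(\om)$ is a function of $vw$. If $w$ is known to lie in a given cell, then for each value of $w$ the law of $vw$ has bounded density with respect to the uniform law on one ball of radius $2e^{-\ep N}$. So, given $D$, the remaining information is bounded. Thus $I_N\le C\ep N+o(N)$, and $i=0$ because $\ep$ is arbitrary.

It follows that the law of $z(\om)$ given $\om^-$ and $g_1$ does not depend on $g_1$. Since $z(\om)=c_{j-1}z(\theta^{j-1}\om)$, its law given $\om^-,g_1,\dots,g_j$ does not depend on $g_j$ either. So $z(\om)$ is conditionally independent of the whole future given the past. As it is a function of $\om$, it is a function of the past.
\end{proof}

We can now write $y(\om)=u(\om^-)n(\om)z(\om^-)$. Thus, for almost every past $\alpha$, the measure $\sigma$ is carried by a single orbit $O_\alpha$ of the group $\exp\fq(\alpha)$. In particular it is carried by a single $G$-orbit, which we identify with $G/H$, where $U^+\subseteq H\subseteq P$. The projection to $G/P$ maps $O_\alpha$ diffeomorphically onto an open set, so $O_\alpha$ is an embedded submanifold of $G/H$.

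\begin{proposition}\label{open}
If $\mu$ is diffuse, then $H$ is open in $P$.
\end{proposition}

\begin{proof}
For $y\in G/H$ let $\fj_y$ be the intersection of the spaces $\fq+\fs_y$, over all conjugates $\fq$ of $\fu^-$ with $\fq\cap\fs_y=0$. The spaces $\fj_y/\fs_y$ form a $G$-invariant distribution on $G/H$. If $Z\notin\fj_y$, then Lemma \ref{generic} shows that $\fq(\alpha)\cap\fs_y=0$ and $Z\notin\fq(\alpha)+\fs_y$ for almost every $\alpha$. So for $k=\dim G$ independent pasts $\alpha_1,\dots,\alpha_k$, almost surely
\[
\fq(\alpha_i)\cap\fs_y=0\ \text{ for all }i,\qquad \fj_y=\bigcap_i(\fq(\alpha_i)+\fs_y).
\]
Fix $\alpha_1,\dots,\alpha_k$ for which this holds at $\sigma$-almost every $y$, and for which $O'=\bigcap_iO_{\alpha_i}$ has full measure.

Near such a point $y\in O'$, the local orbits of $\exp\fq(\alpha_i)$ are the fibres of a submersion $\varphi_i$. The kernel of the differential of $(\varphi_1,\dots,\varphi_k)$ contains our distribution and equals it at $y$. Hence it equals it near $y$. So the distribution is integrable, and by the constant rank theorem a neighbourhood of $y$ in $O'$ lies in one leaf. It follows that $\sigma$ is carried by countably many leaves.

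Finitely many leaves have maximal measure. As $\sigma$ is stationary, they are permuted by a subgroup $\Gamma$ with $\mu(\Gamma)=1$. Let one of them pass through $y$. It equals $Jy$, where $J$ is the analytic subgroup with Lie algebra $\fj_y$. A subgroup $\Gamma'$ of finite index in $\Gamma$ preserves this leaf. So $\Gamma'\subseteq JH_y$, where $H_y$ is the stabilizer of $y$, and $\Gamma'$ normalizes $\fj_y$. Since $G$ is connected, $\Gamma'$ is dense, and therefore $J$ is normal. As $J$ contains $S_y$, the set $JH_y$ consists of countably many cosets of $J$. These and finitely many translates of them carry $\mu$. Hence $J=G$. This means that $\dim H=\dim G-\dim\fu^-=\dim P$.
\end{proof}

We now drop the two assumptions made at the beginning of Section 3.

\begin{theorem}\label{main}
Let $G$ be a connected Lie group and $\mu$ an adapted probability measure on $G$ which has a finite first moment and satisfies {\rm(N)}. Then there are a closed subgroup $H$ and a probability measure $\sigma$ on $G/H$ such that \eqref{poisson} defines an isometric isomorphism of $L^\infty(G/H)$ onto $\cH_\mu$. Almost surely $X_n\sigma$ converges weakly to a point mass, and the Lie algebra $\fh(\om)$ of the stabilizer of the limit point satisfies
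\[
\fu(\om)\subseteq\fh(\om)\subseteq\fp(\om).
\]
If $\mu$ is diffuse, then $\fh(\om)=\fp(\om)$, so that the dimension of $G/H$ is the number of negative exponents of $\mu$.
\end{theorem}

\begin{proof}
Suppose first that $G$ is simply connected and $\mu(\{e\})>0$. The measure $X_n\sigma$ is the conditional law of $y(\om)$ given $g_1,\dots,g_n$, so it converges to the point mass at $y(\om)$. The assertions about $\fh(\om)$ are Corollary \ref{unstable} and Proposition \ref{open}. If $h$ is given by \eqref{poisson}, then $h(gX_n)\to F(gy(\om))$ for almost every $(g,\om)$. Hence $F\mapsto h$ is an isometry. It is weakly* continuous, so its range is weakly* closed \cite[Lemma 4.8]{JN}. The range contains the weakly* dense algebra which defines $Y$, and therefore equals $\cH_\mu$.

In general, let $\tilde G$ be the universal covering group and $D$ the kernel of the covering. Lift $\mu$ by a Borel section which increases $|g|$ by at most $1$. Let $\tilde\mu$ be the average of this lift and a finitely supported measure on $D$ which charges $e$ and a set of generators. Then $\tilde\mu$ is adapted and has a finite first moment. It is diffuse if $\mu$ is. It also satisfies (N). Indeed, if $\tilde\mu$ is purely atomic modulo a closed normal subgroup with Lie algebra $\fj$, then $\mu$ is purely atomic modulo the kernel of the action of $G$ on $\fg/\fj$. The two quotient algebras differ only by the centre of $\fg/\fj$, so one has a positive exponent if the other does.

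The projection of $\tilde\mu$ is $\frac12(\delta_e+\mu)$. It has the same harmonic functions as $\mu$, and its random walk is that of $\mu$ with idle steps inserted. So $\cH_\mu$ is the space of $D$-invariant elements of $\cH_{\tilde\mu}\cong L^\infty(\tilde G/\tilde H)$, which is $L^\infty(\tilde G/\overline{D\tilde H})$. Central elements preserve the flags, so $\overline{D\tilde H}\subseteq P$. We take for $H$ the image of $\overline{D\tilde H}$ in $G$.
\end{proof}

\begin{remark}\label{cont}
If $h\in\cH_\mu$ is left uniformly continuous, then the translates of the corresponding $F$ depend continuously on the group element in norm. So $F$ has a continuous representative, and \eqref{poisson} holds at every $g$.
\end{remark}

\section{The Choquet-Deny theorem and harmonic vectors}

We conclude with three consequences of Theorem \ref{main}.

\begin{corollary}
Under the hypotheses of Theorem \ref{main}, every bounded $\mu$-harmonic function is constant almost everywhere if and only if $\mu$ has no negative exponent.
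\end{corollary}

\begin{proof}
If some exponent is negative, then $\fh(\om)\subseteq\fp(\om)\ne\fg$. If none is, we may pass to $\tilde\mu$ as above, and then $U^-=\{e\}$. The orbit $O_\alpha$ which carries $\sigma$ is a single point. This point is fixed by the support of the measure, hence by the whole group.
\end{proof}

Every connected locally compact group has a compact normal subgroup with a Lie quotient, and the formula passes to such groups.

\begin{corollary}\label{lc}
Let $G$ be a connected second countable locally compact group and $K$ a compact normal subgroup such that $G/K$ is a Lie group. If the image of $\mu$ in $G/K$ satisfies the hypotheses of Theorem \ref{main}, then \eqref{poisson} defines an isometric isomorphism of $L^\infty(G/H)$ onto $\cH_\mu$ for some $H$ and $\sigma$.
\end{corollary}

\begin{proof}
Let $(Y,\sigma)$ be a compact model for $(G,\mu)$ as in Section 4, without the condition on flags. The functions in $C(Y/K)$ correspond to left uniformly continuous harmonic functions on $G/K$. By Remark \ref{cont} there is a continuous equivariant map from the homogeneous boundary of $G/K$ to $Y/K$, and it carries the Poisson kernel to the image of $\sigma$. Hence $\sigma$ is carried by one $G$-orbit. The first paragraph of the proof of Theorem \ref{main} now gives the isomorphism.
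\end{proof}

As in \cite{JN}, let $E$ be the dual of a Banach space $E_*$, and let $\pi$ be the adjoint of a strongly continuous isometric representation $\pi_*$ of $G$ in $E_*$. Write $\cH_{\mu\pi}$ for the space of $x\in E$ with $\int\pi(g)x\,\mu(dg)=x$, and $E^H$ for the space of vectors fixed by $H$. We do not assume that $E_*$ is separable.

\begin{corollary}
Under the hypotheses of Theorem \ref{main} or of Corollary \ref{lc}, the weak* integral
\[
v\mapsto\int_{G/H}\pi(g)v\ \sigma(d(gH))
\]
is an isometric isomorphism of $E^H$ onto $\cH_{\mu\pi}$.
\end{corollary}

\begin{proof}
The map takes values in $\cH_{\mu\pi}$ because $\mu*\sigma=\sigma$. If $x$ is the image of $v$ and $x_*\in E_*$, then $g\mapsto\langle x_*,\pi(g)x\rangle$ is the Poisson integral of $gH\mapsto\langle x_*,\pi(g)v\rangle$. These two continuous functions have the same supremum norm, so $\|x\|=\|v\|$.

Conversely, let $x\in\cH_{\mu\pi}$. For each $x_*$ the function $g\mapsto\langle x_*,\pi(g)x\rangle$ is harmonic and left uniformly continuous. By Remark \ref{cont} it is the Poisson integral of a unique continuous function $F_{x_*}$, of norm at most $\|x_*\|\|x\|$. Define $v\in E$ by $\langle x_*,v\rangle=F_{x_*}(H)$. By equivariance, $F_{x_*}(gH)=\langle x_*,\pi(g)v\rangle$. Hence $v\in E^H$, and $x$ is its image.
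\end{proof}

For the right regular representation in $B(L^2(G))$, this identifies the harmonic operators of \cite[Example 2.7]{JN} with the commutant of the right translations by $H$. For a compact $G$-space $\mathcal X$ and $E=M(\mathcal X)$, it identifies the $\mu$-stationary measures with the $H$-invariant ones.

\begin{remark}
Condition (N) is sufficient for the boundary to be homogeneous, but we do not claim that it is necessary. Example \ref{atomic} shows that a purely atomic measure can have a larger boundary than its exponents predict. The present argument does not decide for which purely atomic measures this happens.
\end{remark}

\end{document}
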